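\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Optimal Gaussian Bounds for Subelliptic Heat Kernels\\ on Nilpotent Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the subelliptic heat kernel of a nilpotent Lie group of derived length at most $\ell$, where $\ell\ge2$, satisfies
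\[
p_t\ \ge\ \frac{c}{V(\sqrt t)}\exp\Big(-\frac{d^2}{4t}-C\Big(\frac{d^2}{t}\Big)^{1-1/\ell}\Big),
\]
where $d$ is the Carnot--Carath\'eodory distance and $V$ is the volume of a ball. For every $\ell$, the exponent $1-1/\ell$ is the best possible for this class of groups. For groups of step $s$ the best exponent is $1-1/(c_*\log s+O(1))$, where $c_*=0.3733\ldots$ is an explicit constant. It follows that the optimal remainder in Varadhan's formula, over all compact subriemannian manifolds of step $s$, is $t^{1/(c_*\log s+O(1))}$. No assumption is made on abnormal geodesics.
\end{abstract}

\section{Introduction}

On the Heisenberg groups, and more generally on groups of H-type, the subelliptic heat kernel $p_t$ is comparable to the Gaussian $e^{-d^2/4t}$ times an explicit factor of polynomial size. This was proved by Li \cite{li} and Eldredge \cite{eldredge}, and the latter paper closes with the problem of treating more general nilpotent Lie groups. The later precise estimates, such as \cite{li-zhang,lmz}, concern particular groups of step two and start from an integral formula for $p_t$. For an arbitrary nilpotent group, the best bounds we know of are
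\begin{equation}\label{known}
\frac{c(\eps)}{V(\sqrt t)}\,e^{-\frac{d^2}{(4-\eps)t}}\ \le\ p_t\ \le\ \frac{C}{V(\sqrt t)}\Big(1+\frac{d^2}{t}\Big)^{N}e^{-\frac{d^2}{4t}} .
\end{equation}
The lower bound is due to Varopoulos \cite{varopoulos}, and the upper bound goes back to Davies and Pang \cite{davies-pang} and Sikora \cite{sikora96}; see \cite[Section 1]{lmz} for a recent account. The upper bound has the exact Gaussian factor. The lower bound does not, and it says only that the ratio of $p_t$ to the Gaussian is at least $e^{-o(d^2/t)}$.

Our main results, Theorems \ref{lower} and \ref{upper}, determine how small this ratio can be. If the group has derived length at most $\ell\ge2$ and step at most $s$, then
\begin{equation}\label{main}
p_t\ \ge\ \frac{c}{V(\sqrt t)}\exp\Big(-\frac{d^2}{4t}-C\Big(\frac{d^2}{t}\Big)^{1-1/\lambda}\Big)
\end{equation}
holds with $\lambda=\ell$, and also with $\lambda=c_*\log s+3$. Here
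\begin{equation}\label{cstar}
c_*=\max_{K>1}\frac{1-2/K}{\log K}=0.3733\ldots
\end{equation}
Both statements are sharp. No $\lambda<\ell$ works for all groups of derived length $\ell$, and no $\lambda<c_*\log s$ works for the free nilpotent groups of step $s\ge3$. In particular, estimates with a polynomial correction already fail in step three, and in high step the correction can be almost as strong as the Gaussian itself. By Young's inequality, \eqref{main} also gives $c(\eps)=\exp(-C\eps^{1-\ell})$ in \eqref{known}.

The same question arises for a H\"ormander operator on a compact manifold. L\'eandre \cite{leandre} proved Varadhan's formula $4t\log p_t\to-d^2$ in this setting. Finer asymptotics were found by Ben Arous \cite{benarous} off the cut locus, and by Barilari, Boscain and Neel \cite{bbn} on it, but these results exclude abnormal minimizers. In Theorem \ref{manifold} we prove that in step $s$
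\[
|4t\log p_t(x,y)+d(x,y)^2|\le C\,t^{1/(c_*\log s+4)}
\]
uniformly in $x$ and $y$, and that $c_*$ cannot be replaced by a smaller constant. A different question that arose from \cite{eldredge}, the $L^1$ gradient inequality for the semigroup, was recently settled on all nilpotent groups by Baudoin and Yang \cite{baudoin-yang}. Their work does not concern the constant in the Gaussian.

The derived length enters as follows. A Brownian path that follows a geodesic accumulates errors in the commutator subgroup. These can be cancelled by inserting a few short loops, at the price of new errors in the next derived subgroup. The new errors are cancelled by longer and rarer loops, and so on. Each term of the derived series thus needs its own length scale. Our examples show that none of these scales can be dispensed with.

Some of the ingredients are familiar. Loops are used to correct the endpoint of a horizontal curve in \cite{leonardi-monti,hakavuori-ledonne}. Our examples iterate the Martinet integral $\int x^2\,dy$, whose rigidity is well known from \cite{bryant-hsu,montgomery}. Ben Arous and L\'eandre \cite{bal} showed that such positive functionals can make a heat kernel with drift exponentially small on the diagonal. Breuillard and Le Donne \cite{bld} related abnormal geodesics to slow convergence to the asymptotic cone. Apart from standard heat kernel bounds and, in Section \ref{euler-sec}, two estimates from rough path theory, the paper is self-contained.

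\section{Nilpotent groups}

Let $G$ be a connected nilpotent Lie group with identity $e$. Let $X_1,\dots,X_k$ be left-invariant vector fields that generate its Lie algebra $\g$. The \emph{step} is at most $s$ if all brackets of length $s+1$ vanish. Put $\g^{(0)}=\g$ and $\g^{(i+1)}=[\g^{(i)},\g^{(i)}]$, and write $\g'=\g^{(1)}$, $\g''=\g^{(2)}$. The \emph{derived length} is at most $\ell$ if $\g^{(\ell)}=0$. We always take $s,\ell\ge2$.

We call $G$ a \emph{Carnot group} if it is simply connected and $\g=V_1\oplus\dots\oplus V_s$, where the $X_i$ form a basis of $V_1$ and $[V_1,V_j]=V_{j+1}$. In that case we fix an inner product for which the layers are orthogonal and the $X_i$ are orthonormal. For $a\neq0$, the dilation $\delta_a$ is the automorphism that multiplies $V_j$ by $a^j$. We put $Q=\sum j\dim V_j$. See \cite{blu} for background.

Let $F_{k,s}$ be the free nilpotent group of step $s$ on $k$ generators, and let $F_{k,s,\ell}$ be its quotient by the $\ell$-th derived subgroup. Both are Carnot groups. Every $G$ of step at most $s$ and derived length at most $\ell$ is the image of $F_{k,s,\ell}$ under a homomorphism that respects the generators.

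We use the Baker--Campbell--Hausdorff formula in the form
\begin{equation}\label{bch}
\log\prod_{i=1}^P\exp Y_i=\sum_iY_i+\sum_{r=2}^s\ \sum_{i_1,\dots,i_r}a_{i_1\dots i_r}[Y_{i_1},[\dots,[Y_{i_{r-1}},Y_{i_r}]\dots]] .
\end{equation}
In Dynkin's version of this formula, $a_{i_1\dots i_r}$ depends only on the relative order of the indices. So the coefficients are bounded independently of $P$.

The next definition isolates the algebra needed for the lower bound.

\begin{definition}\label{adm}
Let $G$ be a Carnot group. Let $E_1,\dots,E_m$ be a basis of $\g''$ with $E_\alpha\in V_{n_\alpha}$, and let $3\le\lambda_1\le\dots\le\lambda_m$. Write $\n_\alpha$ for the span of $E_\alpha,\dots,E_m$, with $\n_{m+1}=0$. We call these data an \emph{admissible system} if the following hold.
\begin{enumerate}
\item $[\g,\n_\alpha]\subset\n_{\alpha+1}$ for all $\alpha$.
\item If $\alpha\le\beta$ and $n_\kappa\ge n_\alpha+n_\beta$, and some element of $[\n_\alpha,\n_\beta]$ has a nonzero $E_\kappa$ coordinate, then
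\begin{equation}\label{adm-ineq}
(n_\kappa-1)\lambda_\kappa\ \ge\ (n_\kappa-n_\beta)\lambda_\alpha+(n_\beta-1)\lambda_\beta+n_\kappa-n_\alpha-n_\beta .
\end{equation}
\end{enumerate}
We put $\lambda_0=2$ and call $\lambda_m$ the \emph{exponent} of the system. Thus the exponent is $2$ if $\g''=0$.
\end{definition}

\begin{lemma}\label{systems}
A Carnot group of step at most $s$ and derived length at most $\ell$ has an admissible system of exponent at most $\min\{\ell,\,c_*\log s+3\}$.
\end{lemma}

\begin{proof}
The ideals $\g^{(i)}$ are graded, so there is a homogeneous basis of $\g''$ adapted to all of them. Put $\lambda_\alpha=i+1$ if $E_\alpha\in\g^{(i)}\setminus\g^{(i+1)}$. Order the basis first by $\lambda_\alpha$ and then by $n_\alpha$. Then item 1 holds. In item 2 we have $\lambda_\kappa\ge\lambda_\beta$, and $\lambda_\kappa\ge\lambda_\beta+1$ if $\lambda_\alpha=\lambda_\beta$. In all cases $\lambda_\kappa\ge\max\{\lambda_\alpha+1,\lambda_\beta\}$, which implies \eqref{adm-ineq}. The exponent of this system is at most $\ell$.

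For a second system, order a homogeneous basis by $n_\alpha$ and put $\lambda_\alpha=3+c_*\log(n_\alpha-1)$. Again item 1 holds. In item 2, let $x=(n_\alpha-1)/(n_\kappa-1)$ and $y=(n_\beta-1)/(n_\kappa-1)$, so that $0<x\le y<1$. After division by $n_\kappa-1$, we see that \eqref{adm-ineq} follows from
\[
(1-y)\,c_*\log\tfrac1x+y\,c_*\log\tfrac1y\ \ge\ 1-x-y .
\]
By \eqref{cstar} we have $c_*\log\frac1x\ge1-2x$, and likewise for $y$. If $y\le\frac12$, the left side is therefore at least $1-x-y+(y-x)(1-2y)$, which is enough. If $y\ge\frac12$, it is at least $(1-y)(1-2x)\ge1-x-y$.
\end{proof}

\section{Subriemannian geometry}

A curve $\gamma$ is \emph{horizontal} if $\dot\gamma=\sum u_iX_i(\gamma)$. Its speed is the Euclidean norm $|u|$ of the control. The Carnot--Carath\'eodory distance $d$ is the least length of a horizontal curve joining two points, and we write $d(g)=d(e,g)$. The homomorphism $F_{k,s,\ell}\to G$ does not increase distances. By lifting a minimizer, we see that each $g\in G$ has a preimage at the same distance from the identity.

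On a Carnot group, $d(\exp\sum Y_j)\asymp\sum|Y_j|^{1/j}$ for $Y_j\in V_j$. By homogeneity,
\begin{equation}\label{Ad}
|(\Ad_gY)_j|\le C\,d(g)^{j-i}|Y|\qquad(Y\in V_i,\ j\ge i),
\end{equation}
where the subscript denotes the component in $V_j$. Consequently
\begin{equation}\label{conj}
d(g^{-1}hg)\le C(1+d(g))\,d(h)^{1/s}\qquad\text{if }d(h)\le1 .
\end{equation}
Also, if $g$ is joined to $e$ by a curve of length $l$ for the left-invariant Riemannian metric, then $d(g)\le C(1+l)$. To see this, cut the curve into pieces of length at most $1$.

The rest of this section proves a quantitative rigidity property of the line $\exp(rX_2)$. It will be used only in Section \ref{small-sec}.

\begin{definition}\label{tower}
A \emph{tower} of height $I\ge1$ is a sequence of odd integers $3=j_1<\dots<j_I$ with $j_{i+1}\ge2j_i+3$. Put $\nu_i=\frac12(j_{i+1}-1)-j_i\ge1$ for $i<I$, and $\nu_I=0$. The \emph{exponent} of the tower is
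\[
\lambda=2+\sum_{i<I}\frac{\nu_i}{j_i+\nu_i}=2+\sum_{i<I}\Big(1-\frac{2j_i}{j_{i+1}-1}\Big).
\]
\end{definition}

Given a tower, consider the Euclidean space with coordinates $x$, $y$ and $z_{i,a}$, where $1\le i\le I$ and $0\le a\le\nu_i$. Give $x$ and $y$ weight $1$, and give $z_{i,a}$ weight $j_i+a$. Write $z_i=z_{i,0}$, $w_0=x$ and $w_i=z_{i,\nu_i}$. A \emph{trajectory} is a Lipschitz curve with $\dot x^2+\dot y^2\le1$ and
\begin{equation}\label{system}
dz_i=w_{i-1}^2\,dy,\qquad dz_{i,a}=z_{i,a-1}\,dy\quad(1\le a\le\nu_i).
\end{equation}
Its velocity is thus $\dot xX+\dot yY$, where $X=\partial_x$ and $Y$ are polynomial vector fields. Both are homogeneous of degree $-1$, because $w_{i-1}$ has weight $(j_i-1)/2$.

\begin{lemma}\label{action}
The fields $X,Y$ generate a Lie algebra of complete vector fields, of step at most $j_I$ and derived length at most $I+1$.
\end{lemma}

\begin{proof}
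The bound on the step follows from homogeneity. Regard $(x,y)$ as block $0$ and $\mathbf z_i=(z_{i,a})_a$ as block $i$. Replace $\mathbf z_i$ by $e^{-yS}\mathbf z_i$, where $S$ is the nilpotent shift $(S\mathbf z_i)_a=z_{i,a-1}$, $(S\mathbf z_i)_0=0$. In the new coordinates, the components of $X$ and $Y$ in each block depend only on earlier blocks. Fields with this property are complete and form a Lie algebra. If two of them have zero components in the blocks before $i$, then their bracket has zero components in block $i$ as well.
\end{proof}

Along a trajectory, define the \emph{excess measure} $d\mu=(1-\dot y)\,dr\ge0$. Note that $\dot x^2\,dr\le2\,d\mu$. Let $N_i$ be the largest of the numbers $|x|$ and $|z_{i',a}|^{1/(j_{i'}+a)}$ with $i'\le i$. The next lemma says that $z_i$ is almost increasing.

\begin{lemma}\label{monotone}
There are $\delta,c,C>0$, depending only on the tower, with the following property. Let $1\le i\le I$ and $\sigma>0$. Suppose that a trajectory has $\mu([a,b])\le\sigma$ and $b-a\ge\max\{N_{i-1}(a),\sigma/\delta\}$. Then
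\[
z_i(b)-z_i(a)\ \ge\ c\Big(N_{i-1}(a)^{j_i}+\int_a^bw_{i-1}^2\,dr\Big)-C\sigma^{j_i}.
\]
\end{lemma}

\begin{proof}
Write $N=N_{i-1}$, $w=w_{i-1}$ and $j=j_i$. By homogeneity there is $A\ge1$ such that $N(r')\le A(N(r)+|r'-r|)$ along every trajectory. Put $A'=1+2A$.

We claim that there are $\delta,c>0$ such that
\begin{equation}\label{claim}
z_i(b')-z_i(a')\ge cN(a')^j
\end{equation}
whenever $N(a')\le b'-a'\le A'N(a')$ and $\mu([a',b'])\le\delta N(a')$. If not, we dilate and obtain a sequence of trajectories with $N(a')=1$ and $\mu([a',b'])\to0$, for which the increments of $z_i$ have nonpositive upper limit. The controls $(\dot x,\dot y)$ tend to $(0,1)$ in $L^1$. Along a subsequence, the coordinates occurring in $N$ converge uniformly to those of an integral curve of $Y$. On this curve $N=1$ initially, and $\int w^2\,dr=0$ over an interval of length at least $1$. But if $w\equiv0$, then \eqref{system} forces the coordinates occurring in $N$ to vanish one after another. This proves the claim.

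Now put $h(r)=\max\{N(r),\sigma/\delta\}$, $a_0=a$ and $a_{n+1}=a_n+h(a_n)$. Then $a_1\le b$ and $h(a_{n+1})\le2Ah(a_n)$. Cut $[a,b]$ at the points $a_n$, and join the last, incomplete, piece to the one before it. This partitions $[a,b]$ into intervals $[a',b']$ with $h(a')\le b'-a'\le A'h(a')$.

If $N(a')\ge\sigma/\delta$, then \eqref{claim} applies, and also $\int_{a'}^{b'}w^2\,dr\le CN(a')^j$. Otherwise $N\le C\sigma$ on $[a',b']$, and so
\[
z_i(b')-z_i(a')=\int_{a'}^{b'}w^2\,(dr-d\mu)\ge\int_{a'}^{b'}w^2\,dr-C\sigma^{j-1}\mu([a',b']).
\]
Sum over the intervals. The term $N(a)^j$ comes from the first interval if $N(a)\ge\sigma/\delta$, and is at most $C\sigma^j$ otherwise.
\end{proof}

\begin{proposition}\label{rigid}
Fix a tower of exponent $\lambda$, and let $k\ge2$, $s\ge j_I$ and $\ell\ge I+1$. There are $c,C>0$ such that the following holds for all small $\eps>0$. Let $\gamma:[0,S]\to F_{k,s,\ell}$ be a horizontal curve of unit speed from $e$ to $\exp X_2$, with $S\le1+\eps$. Let $x$ be the $X_1$ coordinate of $\gamma$, extended by zero to $\R$. Then $\int\dot x^2\le2\eps$. Moreover, there is a set $\mathcal G\subset[0,S]$ with $|[0,S]\setminus\mathcal G|\le\frac1{10}$ whose $c\eps^{\lambda-2}$-neighborhood $\Omega$ satisfies
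\[
\int_\Omega x^2\,dr\le C\eps^{2\lambda-1}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{action}, the map that sends $X_1$ to $X$, $X_2$ to $Y$ and the other generators to $0$ integrates to a right action of $F_{k,s,\ell}$. So $\gamma$ gives a trajectory from the origin to the point where $y=1$ and all other coordinates vanish. Extend it to $\R$ by the flow of $Y$. Then all coordinates except $y$ vanish outside $[0,S]$, and $\mu(\R)=S-1\le\eps$. In particular $\int\dot x^2\le2\eps$.

Let $\mathcal G$ be the set of $r_0\in[0,S]$ such that $\mu([r_0-h,r_0+h])\le40\eps h$ for all $h>0$. The Hardy--Littlewood inequality gives $|[0,S]\setminus\mathcal G|\le\frac1{10}$. Put
\[
\rho_I=\eps,\qquad\rho_i=\rho_{i+1}\,\eps^{\nu_i/(j_i+\nu_i)},
\]
so that $\rho_1=\eps^{\lambda-1}$. Fix $r_0\in\mathcal G$. We prove by downward induction on $i$ that
\begin{equation}\label{Pi}
|z_i(r)|\le C\rho_i^{j_i}\quad\text{and}\quad N_{i-1}(r)\le C\rho_i\qquad\text{for }|r-r_0|\le c\rho_i/\eps .
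\end{equation}
For $i=I$, apply Lemma \ref{monotone} with $\sigma=\eps$ to $[-R,r]$ and to $[r,R]$, with $R$ large. Since $z_I(\pm R)=0$, this gives \eqref{Pi} for all $r$.

Suppose \eqref{Pi} holds for $i+1$. Write $\rho=\rho_{i+1}$, $j=j_i$, $\nu=\nu_i$ and $z=z_i$. Put
\[
h=\rho_i/\eps=\rho\,\eps^{-j/(j+\nu)} .
\]
Both $\rho/h$ and $\eps h/\rho$ tend to $0$ with $\eps$. Hence $N_i\le C\rho$ on $[r_0-h,r_0+h]$. Furthermore, Lemma \ref{monotone} applies, with $\sigma=40\eps h=40\rho_i$, to every subinterval of length comparable to $h$.

Let $Z(h')$ be the supremum of $|z|$ on $[r_0-h',r_0+h']$. Fix $h'\in[4^{-j}h,h]$ and a point $a$ with $|a-r_0|\le h'/4$. On the interval $J=[r_0+h'/2,\,r_0+h']$, the lemma gives
\begin{equation}\label{above}
z-z(a)\ge-C\rho_i^j .
\end{equation}
Choose a smooth $\phi\ge0$ of integral $1$, supported in $y(r_0)+[0.6h',0.9h']$, with $|\phi|\le C/h$ and $|\phi^{(\nu)}|\le C/h^{\nu+1}$. On $J$, the difference between $y(r)-y(r_0)$ and $r-r_0$ is at most $40\eps h'$. So the values of $y$ at the two ends of $J$ lie on opposite sides of the support of $\phi$. Therefore $\int_J\phi(y)\,dy=1$, and $\nu$ integrations by parts using \eqref{system} give
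\[
\Big|\int_J\phi(y)z\,dy\Big|=\Big|\int_J\phi^{(\nu)}(y)w_i\,dy\Big|\le Ch^{-\nu}\rho^{j+\nu}=C\rho_i^j .
\]
On the other hand, $dy=dr-d\mu$ and \eqref{above} give
\[
\int_J\phi(y)(z-z(a))\,dy\ge-C\rho_i^j-C\eps Z(h').
\]
Hence $z(a)\le C\rho_i^j+C\eps Z(h')$. The interval $[r_0-h',r_0-h'/2]$ gives the same bound for $-z(a)$. We have shown that
\[
Z(h'/4)\le C\rho_i^j+C\eps Z(h').
\]
Since $Z(h)\le Ch^j$ and $\eps h=\rho_i$, applying this $j$ times gives $Z(4^{-j}h)\le C\rho_i^j$. Finally, for $|r-r_0|\le4^{-j-1}h$, Lemma \ref{monotone} on $[r,r_0+4^{-j}h]$ gives $N_{i-1}(r)\le C\rho_i$. This proves \eqref{Pi}.

Let $H=c\rho_1/\eps=c\eps^{\lambda-2}$. By \eqref{Pi} with $i=1$ and Lemma \ref{monotone}, the integral of $x^2$ over $[r_0-H,r_0+H]$ is at most $C\rho_1^3$. The $H/2$-neighborhood of $\mathcal G$ is covered by at most $C/H$ such intervals. Since $\rho_1^3/H\le C\eps\rho_1^2=C\eps^{2\lambda-1}$, the proof is complete.
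\end{proof}

\section{The heat kernel and its estimates}

Let $L=\sum X_i^2$, and let $p_t$ be the kernel of $e^{tL}$ with respect to Haar measure. It is the density at time $t$ of the Brownian motion $B$ with generator $L$, which has independent stationary increments. Let $V(r)$ be the volume of a ball of radius $r$. On a Carnot group $V(r)=cr^Q$, and $\delta_aB_t$ has the law of $B_{a^2t}$.

From \cite[Chapter IV]{vsc} we use volume doubling, the scale-invariant parabolic Harnack inequality, and the lower bound
\begin{equation}\label{crude}
p_t(g)\ge cV(\sqrt t)^{-1}e^{-Cd(g)^2/t}.
\end{equation}
We also use the upper bound in \eqref{known}; see \cite{sikora96,sikora04}. Constants may depend on the group and on the generators. We can now state our results.

\begin{theorem}\label{lower}
Let $G$ be a connected nilpotent Lie group of step at most $s$ and derived length at most $\ell$, and let $\lambda=\min\{\ell,\,c_*\log s+3\}$. There are $c,C,N>0$ such that, for all $g\in G$ and $t>0$,
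\[
c\exp\Big(-C\Big(\frac{d(g)^2}{t}\Big)^{1-1/\lambda}\Big)\ \le\ V(\sqrt t)\,e^{\frac{d(g)^2}{4t}}\,p_t(g)\ \le\ C\Big(1+\frac{d(g)^2}{t}\Big)^N .
\]
\end{theorem}

Only the lower bound is new. The next theorem shows that it cannot be improved in general.

\begin{theorem}\label{upper}
Fix a tower of exponent $\lambda$, and let $G=F_{k,s,\ell}$ with $k\ge2$, $s\ge j_I$ and $\ell\ge I+1$. The point $g=\exp X_2$ has $d(g)=1$, and there is $c>0$ such that, for all small $t$,
\[
p_t(g)\le\exp\Big(-\frac1{4t}-\frac{c\,t^{-1+1/\lambda}}{\log(1/t)}\Big).
\]
\end{theorem}

Let $\Lambda(G)$ be the infimum of those $\lambda\ge1$ for which \eqref{main} holds on $G$. By \cite{eldredge}, it equals $1$ for H-type groups.

\begin{corollary}\label{optimal}
Let $k\ge2$.
\begin{enumerate}
\item For each $\ell\ge2$, the supremum of $\Lambda(G)$ over nilpotent groups of derived length at most $\ell$ equals $\ell$. Indeed, $\Lambda(F_{k,s,\ell})\to\ell$ as $s\to\infty$, and $\Lambda(F_{k,s,2})=2$ for all $s\ge3$.
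\item For each $s\ge3$, we have $c_*\log s<\Lambda(F_{k,s})\le c_*\log s+3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds are Theorem \ref{lower}. By Theorem \ref{upper}, $\Lambda(F_{k,s,\ell})$ is at least the exponent of any tower with $j_I\le s$ and $I\le\ell-1$. For item 1, take $I=\ell-1$ and let all the ratios $j_{i+1}/j_i$ tend to infinity. The exponent then tends to $\ell$, and it equals $2$ when $I=1$.

For item 2, let $K=5.356\ldots$ be the maximizer in \eqref{cstar}. Let $j_{i+1}$ be the least odd integer that is at least $Kj_i+1$. Then $j_{i+1}\le Kj_i+3$, so $j_{i+1}\le4K^i$. Take $I$ maximal with $j_I\le s$, so that $s<4K^I$. The exponent of this tower is at least
\[
2+(I-1)(1-2/K)=2+(I-1)c_*\log K\ge2+c_*\log s-c_*\log(4K)>c_*\log s.\qedhere
\]
\end{proof}

The lower bound also gives a Harnack inequality with the Euclidean leading term.

\begin{corollary}
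Let $G$ and $\lambda$ be as in Theorem \ref{lower}, and let $f$ be a positive solution of $\partial_tf=Lf$ on $G\times(0,\infty)$. If $0<\tau\le t$ and $R=d(g,h)/\sqrt\tau$, then
\[
f(g,t)\le f(h,t+\tau)\exp\big(\tfrac14R^2+C(1+R)^{2-2/\lambda}\big).
\]
\end{corollary}

\begin{proof}
Let $\theta=1/(2+R^2)$. The heat semigroup gives the minimal nonnegative solution, so
\[
f(h,t+\tau)\ge\int p_{(1-\theta)\tau}(h^{-1}z)\,f(z,t+\theta\tau)\,dz .
\]
Restrict the integral to $d(g,z)\le\sqrt{\theta\tau}$. There $f(z,t+\theta\tau)\ge cf(g,t)$ by the usual Harnack inequality, and $d(h,z)^2/((1-\theta)\tau)\le R^2+C$. Now apply Theorem \ref{lower}. By doubling, the ratio of volumes that appears is at least $c\theta^C$, and this factor can be absorbed in the exponential.
\end{proof}

Our last result does not require a group structure. Let $\mathcal M$ be a compact connected manifold with a smooth positive measure. Let $X_1,\dots,X_k$ be smooth vector fields whose brackets of length at most $s$ span every tangent space. Let $p_t(x,y)$ be the heat kernel of $-\sum X_i^*X_i$, and let $d$ be the associated distance.

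\begin{theorem}\label{manifold}
In this setting, with $\lambda=c_*\log s+4$,
\[
\sup_{x,y\in\mathcal M}\big|4t\log p_t(x,y)+d(x,y)^2\big|\le Ct^{1/\lambda}\qquad(0<t\le1).
\]
For every $s\ge3$ there is such a structure, with $k=2$, for which the estimate fails with $\lambda=c_*\log s$, even at a single pair of points.
\end{theorem}

Theorem \ref{lower} is proved in two stages. Section \ref{confine-sec} makes the Brownian motion follow a short curve exactly modulo $\g''$. Section \ref{collect-sec} removes the remaining errors by a deterministic procedure. Theorems \ref{upper} and \ref{manifold} are proved in Sections \ref{small-sec} and \ref{euler-sec}.

\section{Confinement}\label{confine-sec}

In this section and the next, $G$ is a Carnot group with an admissible system of exponent $\lambda=\lambda_m$. Let $\eta>0$ be small. For $0\le\alpha\le m$, let $T_\alpha$ be the power of two in $[\eta^{1-\lambda_\alpha},2\eta^{1-\lambda_\alpha})$. Put $T=T_m$ and $\eps=T\eta^\lambda$. Then each $T_\alpha$ divides the next, and
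\[
\eta\le\eps<2\eta,\qquad1\le\eps T_0\le4,\qquad T_\alpha\asymp\eps^{1-\lambda_\alpha}.
\]
For $\alpha\ge1$, put
\begin{equation}\label{q}
q_\alpha=\eps^{n_\alpha}T_\alpha^{n_\alpha-1}.
\end{equation}
All constants are independent of $\eta$ and of the curves considered.

\begin{definition}
A \emph{word} is a finite sequence of letters of two kinds. A \emph{move} is an arbitrary element of $G$. An \emph{error of class $\alpha$} is an element $\exp(\sigma E_\alpha)$, and its \emph{weight} is $|\sigma|/q_\alpha$. The \emph{value} of a word is the product of all its letters. Its \emph{length} is the sum of $d(h)$ over its moves $h$, and its \emph{weight} is the sum of the weights of its errors.
\end{definition}

\begin{lemma}\label{base}
Let $\gamma:[0,T_0]\to G$ be a horizontal curve of speed at most $1$ starting at $e$. Let $h_1,\dots,h_{T_0}$ be independent with density $p_\eps$. With probability at least $\exp(-T_0/4\eps-CT_0)$, the point $\gamma(T_0)$ is the value of a word such that:
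\begin{enumerate}
\item its moves are $h_1,\dots,h_{T_0}$, in this order, together with at most $C$ further moves $a$, each with $d(a)\le C$;
\item its length and its weight are at most $CT_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u:[0,T_0]\to V_1$ be the control of $\gamma$, and write $\gamma_r=\gamma(r)$. Let $b$ be a Brownian motion on $G$ with generator $\eps L$. Let $w$ be its $V_1$ component, a Euclidean Brownian motion of variance $2\eps r$ that drives $b$. Put
\[
v=\Ad_bu-u=v_2+\dots+v_s,\qquad v_j\in V_j .
\]
Then $v_2=[w,u]$, and $|v_j|\le Cd(b)^{j-1}$ by \eqref{Ad}. Let $\xi$ solve $\xi^{-1}\dot\xi=\Ad_\gamma v$ with $\xi_0=e$. By the Stratonovich chain rule, the process
\begin{equation}\label{factor}
\tilde\gamma=\xi\gamma b
\end{equation}
is the solution driven by $u\,dr+dw$.

Let $\|\cdot\|$ be the norm on $\g'$ whose unit ball is the convex hull of
\[
\{\Ad_{\gamma_i}Y:\ i=1,\dots,T_0,\ Y\in\g',\ |Y|\le1\}.
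\]
Every $\gamma_r$ is within distance $1$ of some $\gamma_i$, so $\|\Ad_{\gamma_r}Y\|\le C|Y|$ for all $r\in[0,T_0]$ and $Y\in\g'$. For a constant $A$, let $\mathcal E$ be the event that
\[
d(b_i)\le\sqrt\eps\quad(i=1,\dots,T_0),\qquad\int_0^{T_0}\big(d(b)^2+d(b)^s\big)\,dr\le A,\qquad\Big\|\int_0^{T_0}\Ad_\gamma v_2\,dr\Big\|\le A .
\]
Replacing $w$ by $-w$ replaces $b$ by $\delta_{-1}b$, and $\delta_{-1}$ is an isometry. Hence $\mathcal E$ is invariant under $w\mapsto-w$.

\emph{Step 1: the probability of $\mathcal E$.} Let $\mathcal B$ be the ball of radius $\sqrt\eps$ about $e$. Define a probability measure $\QQ$ by
\[
\frac{d\QQ}{d\PP}=\prod_{i=1}^{T_0}\frac{1_{\mathcal B}(b_i)}{|\mathcal B|\,p_\eps(b_{i-1}^{-1}b_i)} .
\]
By \eqref{crude}, each factor is at most a constant $C$ on the support of $\QQ$. Under $\QQ$, the points $b_i$ are independent and uniform in $\mathcal B$, and they are joined by conditionally independent bridges. Given the past, the law of $b$ on $[i-1,i]$ is at most $C$ times that of a Brownian motion started at $b_{i-1}$. Hence $\EE_\QQ\,d(b_r)^p\le C_p\eps^{p/2}$ for every $p\ge1$. Since $\eps T_0\le4$, the first integral in the definition of $\mathcal E$ has bounded expectation.

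Let $U_i=\int_{i-1}^i\Ad_\gamma v_2\,dr$. These vectors are odd in $w$ and $\QQ$ is symmetric, so they have mean zero. Also $\EE_\QQ\|U_i\|^2\le C\eps$, and $U_i$ is independent of $U_{i'}$ when $|i-i'|\ge2$. By John's theorem, $\|\cdot\|$ is within a factor $\sqrt{\dim\g}$ of a Euclidean norm. Therefore $\EE_\QQ\|\sum U_i\|^2\le C\eps T_0\le C$. For $A$ large we get $\QQ(\mathcal E)\ge\frac12$, and so $\PP(\mathcal E)\ge e^{-CT_0}$.

\emph{Step 2: change of measure.} By the Cameron--Martin theorem, $\tilde\gamma$ is a Brownian motion with generator $\eps L$ under the measure
\[
d\tilde\PP=\exp\Big(-\frac1{2\eps}\int\langle u,dw\rangle-\frac1{4\eps}\int|u|^2\,dr\Big)\,d\PP .
\]
The stochastic integral is odd in $w$ and $\mathcal E$ is symmetric. Hence
\[
\tilde\PP(\mathcal E)\ge e^{-T_0/4\eps}\,\PP(\mathcal E)\ge e^{-T_0/4\eps-CT_0}.
\]
It remains to construct the word on $\mathcal E$, with $h_i=\tilde\gamma_{i-1}^{-1}\tilde\gamma_i$.

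\emph{Step 3: the word.} On $\mathcal E$ we have $\int|v|\,dr\le CT_0$ and $\|\int\Ad_\gamma v\,dr\|\le C$. By \eqref{factor},
\begin{equation}\label{hi}
h_i=(\gamma_{i-1}b_{i-1})^{-1}\,\xi_{i-1}^{-1}\xi_i\,(\gamma_ib_i).
\end{equation}
The element $\gamma_{i-1}^{-1}\xi_{i-1}^{-1}\xi_i\gamma_{i-1}$ is joined to $e$ by a curve of Riemannian length at most $C\int_{i-1}^i|v|\,dr$. So $d(h_i)\le C(1+\int_{i-1}^i|v|\,dr)$, and $\sum d(h_i)\le CT_0$.

By Carath\'eodory's theorem on convex hulls,
\[
\int_0^{T_0}\Ad_\gamma v\,dr=\sum_{i\in\mathcal I}\Ad_{\gamma_i}Y_i,\qquad Y_i\in\g',\quad|Y_i|\le C,
\]
where $\mathcal I\subset\{1,\dots,T_0\}$ has at most $\dim\g+1$ elements. For each $i\in\mathcal I$, insert the move $b_i^{-1}\exp(-Y_i)b_i$ after $h_i$. Add the move $b_{T_0}^{-1}$ at the end. By \eqref{hi}, the product of all the moves is $\xi'\gamma(T_0)$. Here $\xi'$ is the product, in order, of the elements $\xi_{i-1}^{-1}\xi_i$ and $\exp(-\Ad_{\gamma_i}Y_i)$. All of these lie in $\exp\g'$. Since $\g'/\g''$ is abelian, the choice of the $Y_i$ gives $\xi'\in\exp\g''$.

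For $Y\in\g'$ we have $|\delta_{1/T_0}\Ad_{\gamma_r}Y|\le CT_0^{-2}|Y|$, by \eqref{Ad}. So $\delta_{1/T_0}\xi'$ is joined to $e$ by a curve of Riemannian length at most $C/T_0$. Using coordinates of the second kind on $\exp\g''$ and dilating back, we obtain
\[
\xi'^{-1}=\prod_{\alpha=1}^m\exp(\sigma_\alpha E_\alpha),\qquad|\sigma_\alpha|\le CT_0^{n_\alpha-1}.
\]
Place these errors at the start of the word. Its value is then $\gamma(T_0)$. Since $\lambda_\alpha\ge3$, we have $q_\alpha\ge cT_0^{n_\alpha-2}$, so its weight is at most $CT_0$.
\end{proof}

\section{Collection}\label{collect-sec}

Errors of the lowest class can be gathered at a bounded number of places, at the cost of creating errors of higher classes. Admissibility ensures that the weight grows only by a constant factor.

\begin{lemma}\label{collect}
Let $1\le\alpha\le m$ and $A\ge1$. Let $W$ be a word whose length and weight are at most $AT_\alpha$, and whose errors have class at least $\alpha$. Then there is a word with the same value and the same sequence of moves such that:
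\begin{enumerate}
\item its errors have class at least $\alpha$, and at most $\dim\g+1$ of them have class $\alpha$;
\item its weight is at most $C(A)T_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_0=e,z_1,\dots,z_P$ be the partial products of the moves, so that $d(z_p)\le AT_\alpha$. An error $\exp(\sigma E_\beta)$ standing between the $p$-th move and the next will be \emph{represented} by the vector $\sigma\Ad_{z_p}E_\beta\in\n_\beta$. The value of any word $W'$ with these moves is $D(W')z_P$, where $D(W')$ is the ordered product of the exponentials of the representatives.

For $\beta\ge\alpha$, let $\|\cdot\|_\beta$ be the norm on $\n_\beta$ whose unit ball is the convex hull of the vectors
\begin{equation}\label{gens}
\pm T_\alpha q_{\beta'}\Ad_{z_p}E_{\beta'},\qquad\beta'\ge\beta,\quad0\le p\le P .
\end{equation}
Thus $T_\alpha\|Z\|_\beta$ is the least total weight of a family of errors of class at least $\beta$ whose representatives sum to $Z$. We claim that
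\begin{equation}\label{bracket}
\|[Z,Z']\|_{\beta+1}\le C\|Z\|_\alpha\|Z'\|_\beta\qquad(Z\in\n_\alpha,\ Z'\in\n_\beta).
\end{equation}
It suffices to check this on two of the vectors \eqref{gens}. Name their classes $\beta_1\le\beta_2$, so that $\beta_1\ge\alpha$ and $\beta_2\ge\beta$. Up to sign, their bracket is
\[
T_\alpha^2q_{\beta_1}q_{\beta_2}\Ad_{z_p}[\Ad_zE_{\beta_1},E_{\beta_2}]
\]
for some $p$ and some $z$ with $d(z)\le2AT_\alpha$. Expand the inner bracket as $\sum a_\kappa E_\kappa$. By item 1 of Definition \ref{adm}, only indices $\kappa>\beta_2$ occur. They satisfy the hypotheses of item 2 for the pair $\beta_1,\beta_2$. By \eqref{Ad}, $|a_\kappa|\le CT_\alpha^{n_\kappa-n_{\beta_1}-n_{\beta_2}}$. Since $T_\alpha\le T_{\beta_1}$, it is enough to know that
\[
T_{\beta_1}^{\,1+n_\kappa-n_{\beta_1}-n_{\beta_2}}\,q_{\beta_1}q_{\beta_2}\le Cq_\kappa .
\]
On substituting \eqref{q} and comparing powers of $\eps$, this becomes exactly \eqref{adm-ineq}. So \eqref{bracket} holds. It follows that any iterated bracket of between $2$ and $s$ vectors of $\n_\alpha$, at least one of which lies in $\n_\beta$, obeys the corresponding multilinear bound in $\|\cdot\|_{\beta+1}$.

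We now construct words $W_\alpha,\dots,W_m$, each with the given moves and with weight at most $CT_\alpha$, such that
\begin{equation}\label{remainder}
D(W)=\exp(Z_{\beta+1})\,D(W_\beta),\qquad Z_{\beta+1}\in\n_{\beta+1},\quad\|Z_{\beta+1}\|_{\beta+1}\le C .
\end{equation}
By Carath\'eodory's theorem, we may replace the errors of class $\alpha$ in $W$ by at most $\dim\g+1$ such errors, without increasing their total weight or changing the sum of their representatives. Call the result $W_\alpha$. Expand $\log(D(W)D(W_\alpha)^{-1})$ by \eqref{bch}. The linear terms cancel. The $\|\cdot\|_\alpha$ norms of all the representatives have sum at most $2A$. So \eqref{bracket} gives \eqref{remainder} for $\beta=\alpha$.

Suppose $W_{\beta-1}$ has been constructed. Write $Z_\beta=\sum Y_i$, where the $Y_i$ represent errors of class at least $\beta$ and of total weight at most $CT_\alpha$. Insert these errors into $W_{\beta-1}$ at their places, and call the result $W_\beta$. Then
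\[
Z_{\beta+1}=\log\big(\exp(\textstyle\sum Y_i)\,D(W_{\beta-1})\,D(W_\beta)^{-1}\big).
\]
Expand this by \eqref{bch} and multilinearity. The linear terms cancel. The terms that contain no $Y_i$ also sum to zero, as one sees by setting every $Y_i$ equal to $0$. Each remaining term is a bracket with an entry $Y_i\in\n_\beta$, so \eqref{bracket} gives \eqref{remainder}.

Since $\n_{m+1}=0$, the word $W_m$ has the same value as $W$. No errors of class $\alpha$ were added after the first step.
\end{proof}

\begin{proposition}\label{reach}
There is $C$ such that the following holds for all small $\eta$. If $d(g)^2/t=\eta^{-\lambda}$, then there is $t'\in[t,(1+C\eta)t]$ with
\[
\PP\big(d(B_{t'},g)\le\eta\,d(g)\big)\ge\exp\Big(-(1+C\eta)\frac{d(g)^2}{4t}\Big).
\]
\end{proposition}

\begin{proof}
After a dilation we may assume that $d(g)=T$. Then $t=\eps T$. Since $\eta T\ge1$, it suffices to find $t'$ with
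\begin{equation}\label{goal}
\PP(d(B_{t'},g)\le1)\ge\exp(-T/4\eps-CT).
\end{equation}

Let $h_1,\dots,h_T$ be independent with density $p_\eps$. Cut a minimizer from $e$ to $g$ into pieces of length $T_0$, and apply Lemma \ref{base} to each. By independence, all the resulting words exist with probability at least $\exp(-T/4\eps-CT)$. We work on this event, and call the added moves \emph{corrections of type $0$}.

We now proceed in stages $\alpha=1,\dots,m$. At the start of stage $\alpha$, we have $T/T_{\alpha-1}$ words whose values have product $g$. Each has length and weight at most $CT_{\alpha-1}$, and has no errors of class below $\alpha$. Concatenate them in consecutive groups of $T_\alpha/T_{\alpha-1}$, and apply Lemma \ref{collect} to each group. Every surviving error $a=\exp(\sigma E_\alpha)$ of class $\alpha$ has
\[
|\sigma|\le CT_\alpha q_\alpha=C(\eps T_\alpha)^{n_\alpha},\qquad\text{so that}\qquad d(a)\le C\eps T_\alpha .
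\]
Declare these letters to be moves, and call them \emph{corrections of type $\alpha$}. This does not change the values, and the lengths remain at most $CT_\alpha$. So the next stage can begin.

After stage $m$ no errors remain. Thus $g$ is the product of $h_1,\dots,h_T$, in order, with corrections inserted, and the total length is at most $CT$. For each $0\le\alpha\le m$ there are at most $CT/T_\alpha$ corrections of type $\alpha$, each with $d(a)\le C\eps T_\alpha$.

The \emph{pattern} of this product records, for each letter in turn, whether it is one of the $h_i$ or a correction, and in the latter case its type. There are at most $e^{CT}$ patterns. So there is a fixed pattern with the following property. The set $\mathcal H$ of those $(h_i)$ that admit corrections in this pattern, obeying the above bounds and giving the product $g$, has probability at least $\exp(-T/4\eps-CT)$. This set is closed.

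Now run the Brownian motion $B$ over consecutive time intervals, one for each letter of this pattern. Allot time $\eps$ to each $h_i$, and time $\eps^2T_\alpha$ to each correction of type $\alpha$. The total time $t'$ lies in $[\eps T,(1+C\eps)\eps T]$. Condition on the increments over the intervals of the first kind, and suppose that they form a point of $\mathcal H$. Fix corrections for this point.

Let $K$ be a large constant. By \eqref{crude}, the increment allotted to a correction $a$ of type $\alpha$ lies within distance $\eps^K$ of $a$ with probability at least
\[
c\,\eps^{KQ}(\eps^2T_\alpha)^{-Q/2}e^{-CT_\alpha}\ge e^{-C'T_\alpha}.
\]
Here we used $T_\alpha\ge1/\eps$. These increments are independent, so this happens for all the corrections with probability at least $e^{-CT}$. In that case we replace the corrections by the increments one at a time, and \eqref{conj} gives $d(B_{t'},g)\le CT^2\eps^{K/s}$. This is at most $1$ for $K$ large, because $T\le C\eps^{1-\lambda}$. Fubini's theorem now gives \eqref{goal}.
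\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
By Lemma \ref{systems}, the group $F_{k,s,\ell}$ has an admissible system whose exponent is at most the number $\lambda$ in the theorem. Decreasing $\lambda$ only strengthens the lower bound, so we may suppose the two are equal. The homomorphism $F_{k,s,\ell}\to G$ carries Brownian motion to Brownian motion. Lifting $g$ to a point at the same distance from $e$, we see that Proposition \ref{reach} holds on $G$ as well.

By \eqref{crude}, we may assume that $\theta=(t/d(g)^2)^{1/\lambda}$ is small. Let $A=C+1$, with $C$ as in Proposition \ref{reach}, and apply the proposition at time $(1-A\theta)t$. The corresponding $\eta$ is at most $\theta$. We obtain $t'$ with $\theta t\le t-t'\le A\theta t$ and
\[
\PP\big(d(B_{t'},g)\le\theta d(g)\big)\ge\exp\big(-(1+C\theta)d(g)^2/4t\big).
\]
On this event, \eqref{crude} gives
\[
p_{t-t'}(B_{t'}^{-1}g)\ge cV(\sqrt t)^{-1}\exp(-C\theta d(g)^2/t).
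\]
Finally, $p_t(g)=\EE\,p_{t-t'}(B_{t'}^{-1}g)$ and $\theta d(g)^2/t=(d(g)^2/t)^{1-1/\lambda}$.
\end{proof}

\section{Small deviations}\label{small-sec}

We turn to the upper bound. By Proposition \ref{rigid}, a path to $\exp X_2$ must either waste energy or keep its $X_1$ coordinate unusually small. We show that both alternatives are unlikely.

\begin{proof}[Proof of Theorem \ref{upper}]
Let $\theta_1$ and $\theta_2$ be small constants, to be chosen in this order. For small $t$, put
\[
\eps=(\theta_1t)^{1/\lambda},\qquad M=\Big\lfloor\frac{\theta_2\,\eps}{t\log(1/t)}\Big\rfloor,\qquad\tau=\frac tM .
\]
By the semigroup property,
\begin{equation}\label{CK}
p_t(g)=\int\prod_{i=1}^Mp_\tau(h_i)\,dh_1\cdots dh_{M-1},\qquad\text{where }h_1\cdots h_M=g .
\end{equation}
Let $l_i=d(h_i)$ and $\mathcal A=M\sum l_i^2$. We split the integral into two regions.

\emph{The region $\mathcal A>1+\eps$.} By the upper bound in \eqref{known}, both the integral and the supremum of the function
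\[
h\mapsto p_\tau(h)\exp\big((1-\eps/4)\,d(h)^2/4\tau\big)
\]
are at most $t^{-C}$, with $C$ independent of $\theta_1,\theta_2$ once $t$ is small. Also $\sum l_i^2/4\tau=\mathcal A/4t$, and $(1-\eps/4)(1+\eps)\ge1+\eps/2$. So this region contributes at most
\[
\exp\Big(-\frac1{4t}-\frac\eps{8t}+CM\log\frac1t\Big)\le\exp\Big(-\frac1{4t}-\frac\eps{16t}\Big),
\]
provided $\theta_2$ is small.

\emph{The region $\mathcal A\le1+\eps$.} Join the consecutive points $g_i=h_1\cdots h_i$, starting from $g_0=e$, by minimizers. This gives a curve of unit speed from $e$ to $g$, of length $S=\sum l_i\in[1,1+\eps]$. Let $x$, $\mathcal G$ and $\Omega$ be as in Proposition \ref{rigid}. Write $x_i$ and $y_i$ for the $X_1$ and $X_2$ coordinates of $g_i$.

We have
\[
\sum_i(l_i-1/M)^2=(\mathcal A-2S+1)/M\le\eps/M .
\]
So $l_i\ge1/(2M)$ for all but at most $4\eps M$ indices. For such an index, let $J_i$ be the parameter interval of length $1/(2M)$ that ends at $g_i$. These intervals do not overlap, so at most $M/5$ of them miss $\mathcal G$. The others lie in $\Omega$, because
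\[
1/M\asymp\eps^{\lambda-1}\log(1/t)=o(\eps^{\lambda-2}).
\]
Hence, for small $t$, there is a set $\mathcal I$ of at least $3M/4$ indices $i<M$ with $J_i\subset\Omega$.

For $i\in\mathcal I$ we have $x_i^2\le2M\int_{J_i}x^2+2\int_{J_i}|x\dot x|$. Sum over $\mathcal I$, and use the Cauchy--Schwarz inequality, Proposition \ref{rigid} and the bound $M\le\eps^{1-\lambda}$. This gives
\[
\sum_{i\in\mathcal I}x_i^2\le CM\eps^{2\lambda-1}+C\eps^\lambda\le C_0\eps^\lambda=C_0\theta_1M\tau,
\]
where $C_0$ does not depend on $\theta_1$ or $\theta_2$. Consequently
\begin{equation}\label{small}
|x_i|\le2\sqrt{C_0\theta_1\tau}\quad\text{for at least $M/2$ indices }i<M .
\end{equation}

In \eqref{CK}, regard $h_1,\dots,h_{M-1}$ as independent random variables with density $p_\tau$. Then $(x_i)$ and $(y_i)$ are independent Gaussian random walks with steps of variance $2\tau$. Given the past, each inequality in \eqref{small} has probability at most $2\sqrt{C_0\theta_1}$. So \eqref{small} has probability at most $2^M(2\sqrt{C_0\theta_1})^{M/2}$, which is at most $e^{-M}$ if $\theta_1$ is small.

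In this region $|1-y_{M-1}|\le l_M\le2$. So \eqref{known} bounds the remaining factor by
\[
p_\tau(h_M)\le t^{-C}\exp\big(-(1-y_{M-1})^2/4\tau\big).
\]
The exponential is independent of $(x_i)$, and its expectation is $\sqrt{\tau/t}\,e^{-1/4t}$. The region therefore contributes at most $t^{-C}e^{-1/4t-M}$. Since $M\asymp t^{-1+1/\lambda}/\log(1/t)$, the theorem follows.
\end{proof}

\section{Euler approximation}\label{euler-sec}

To pass to manifolds, we use the free nilpotent group on short time intervals. Embed $\mathcal M$ in a Euclidean space, and extend the $X_i$ to compactly supported smooth fields. The step-$s$ \emph{signature} of a driving path $w$ in $\R^k$ is the endpoint $h\in F_{k,s}$ of the curve that it drives from $e$. Let $\|w\|$ be the homogeneous $5/2$-variation norm of $w$ together with its area. We use the following facts.
\begin{enumerate}
\item Suppose $\|w\|\le A\eps\le1$. The solution of $dZ=\sum X_i(Z)\circ dw^i$ started at $z$ ends within $C(A\eps)^{s+1}$ of the step-$s$ Euler approximation. This approximation depends only on $z$ and $h$, and is locally Lipschitz in $h$, uniformly in $z$. See \cite[Chapter 10]{friz-victoir}.
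\item For Brownian motion on $[0,\tau]$, we have $\PP(\|w\|>r)\le Ce^{-cr^2/\tau}$. See \cite[Chapter 13]{friz-victoir}.
\item On $\mathcal M$ we have $d(x,y)\le C|x-y|^{1/s}$ \cite{nsw}. For $t\le1$, we have $p_t\ge ce^{-Cd^2/t}$ \cite{jsc} and $p_t\le Ct^{-C}e^{-d^2/4t}$ \cite{sikora04}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{manifold}]
By fact 3, we need only prove the lower bound on $p_t$, and only for small $t$. Put
\[
M=\lceil t^{-1/\lambda}\rceil,\qquad\eps=1/M,\qquad\tau=t/(M+1),\qquad D=d(x,y).
\]
Cut a minimizer from $x$ to $y$ into $M$ pieces of equal length. Let $\Phi_i$ be the flow map of the control of the $i$-th piece, and let $g_i\in F_{k,s}$ be its signature. Then $d(g_i)\le D\eps$, the map $\Phi_i$ is $e^{C\eps}$-Lipschitz, and $\Phi_M\circ\dots\circ\Phi_1(x)=y$.

Let $Z$ be the diffusion with generator $\sum X_i^2$ started at $x$, and let $w$ be its driving Brownian motion. Let $\mathcal E_i$ be the event that, on $[(i-1)\tau,i\tau]$, the signature of $w$ is within distance $\eps^{s+1}$ of $g_i$ and $\|w\|\le A\eps$. Theorem \ref{lower} holds on $F_{k,s}$ with exponent $\lambda-1$. Since $\eps^2/\tau\asymp M^{\lambda-1}$, the correction term there is $O(\eps^3/\tau)$, and $\eps^3/\tau$ is much larger than $\log M$. Thus the condition on the signature has probability at least $\exp(-(D^2+C\eps)\eps^2/4\tau)$. By fact 2, if $A$ is a large constant, the condition on $\|w\|$ removes at most half of this. The events $\mathcal E_i$ are independent, so their intersection $\mathcal E$ satisfies
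\[
\PP(\mathcal E)\ge\exp\big(-(D^2+C\eps)/4t\big).
\]

On $\mathcal E$, fact 1 gives $|Z_{i\tau}-\Phi_i(Z_{(i-1)\tau})|\le C\eps^{s+1}$ for each $i$. By the Lipschitz bound on the $\Phi_i$, we get $|Z_{M\tau}-y|\le C\eps^s$. Hence $d(Z_{M\tau},y)\le C\eps$.

The operator $-\sum X_i^*X_i$ differs from $\sum X_i^2$ by the bounded horizontal drift $\sum(\operatorname{div}X_i)X_i$. By Girsanov's theorem, $Z$ has this operator as its generator under a measure $\PP'=\mathcal D\,\PP$, where $\EE\,\mathcal D^{-M}\le e^{CM^2t}$. H\"older's inequality gives
\[
\PP'(\mathcal E)\ge\PP(\mathcal E)^{1+\eps}(\EE\,\mathcal D^{-M})^{-\eps}\ge\exp\big(-(D^2+C\eps)/4t\big).
\]
On $\mathcal E$, fact 3 gives $p_\tau(Z_{M\tau},y)\ge ce^{-C\eps/t}$. Therefore
\[
p_t(x,y)=\EE'\,p_\tau(Z_{M\tau},y)\ge c\exp\big(-(D^2+C\eps)/4t\big).
\]
Since $\eps\le t^{1/\lambda}$, this is the required bound.

For the last assertion, choose a lattice $\Gamma$ in $F_{2,s}$. After dilating it, we may assume that $d(a)\ge10$ for all $a\in\Gamma\setminus\{e\}$. Let $\mathcal M=\Gamma\backslash F_{2,s}$ and $g=\exp X_2$. The points $\Gamma e$ and $\Gamma g$ are at distance $1$, and the heat kernel between them is $\sum_{a\in\Gamma}p_t(ag)$. By \eqref{known}, the terms with $a\neq e$ have sum at most $e^{-1/t}$ for small $t$. To the term $p_t(g)$, apply Theorem \ref{upper} with the tower from the proof of Corollary \ref{optimal}, whose exponent exceeds $c_*\log s$.
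\end{proof}

\section{Conclusion}

Our bounds are optimal over classes of groups, and they need not be attained on a given group. For instance, an H-type group has derived length two but a polynomial correction. Admissible systems give an upper bound for $\Lambda(G)$ that can be adapted to each Lie algebra, but we do not have a formula for $\Lambda(G)$ itself.

For the free nilpotent groups, we have determined $\Lambda$ up to an additive constant of at most $3$. One obstacle to an exact value is that our towers use only odd layers, where an error can have a definite sign, while the collection procedure treats all layers alike. Closing the gap seems to require deciding whether errors in even layers can always be made to cancel along a minimizing geodesic.

\end{document}
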